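# Sharp propagation of chaos for vortex and Coulomb systems at every temperature, uniformly in time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the two-dimensional viscous vortex system and the repulsive Coulomb gas in dimensions two and three. We prove that the relative entropy of $k$ out of $N$ particles with respect to the mean-field law is $O(k^2/N^2)$, uniformly in time and for every interaction strength. This rate is optimal. For vortices, it answers a question of S. Wang. The proof combines the time-uniform log-Sobolev method of Monmarché, Ren and Wang with a new inequality that derives sharp local chaos from a global likelihood bound.

## 1. Introduction

Let $d\in\{2,3\}$. We work on $\mathbb T^d$ with $U=0$, or on $\mathbb R^d$ with $U(x)=\kappa|x|^2/2$, $\kappa>0$. Let $g$ be the Coulomb potential: $-\Delta g=\delta_0-1$ on $\mathbb T^d$ and $-\Delta g=\delta_0$ on $\mathbb R^d$. Set
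$$K=M\nabla g,\qquad M=J-\beta I,$$
where $J$ is an antisymmetric matrix and $\beta\ge0$. If $d=3$ we require $\beta>0$. The case $d=2$, $\beta=0$ is the vortex model for the Navier–Stokes equation, and $J=0$ is the Coulomb gas.

The particle system and its mean-field limit are
$$dX_i=-\nabla U(X_i)\,dt+\frac1{N-1}\sum_{j\ne i}K(X_i-X_j)\,dt+\sqrt2\,dB_i,\qquad 1\le i\le N,$$
$$\partial_t\rho_t=\Delta\rho_t-\nabla\cdot(b_t\rho_t),\qquad b_t=K*\rho_t-\nabla U.$$
Any positive viscosity or temperature reduces to this form by a time change.

The initial positions are i.i.d. with a smooth positive density $\rho_0$ such that
$$\text{all derivatives of positive order of }\log\rho_0+U\text{ are bounded.}\tag{1.1}$$
Let $F_t$ be the law of the $N$ particles and $F_{k,t}$ its $k$-particle marginal. Put $H_k(t)=H(F_{k,t}\mid\rho_t^{\otimes k})$, where $H$ is the unnormalized relative entropy.

### Previous results

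Lacker [1] discovered that $H_k=O(k^2/N^2)$ for bounded or Lipschitz interactions, whereas a global bound $H_N=O(1)$ gives only $O(k/N)$. Time-uniform versions for weak interactions are in [2, 3].

For vortices, the rate $k/N$ is due to Jabin and Z. Wang [4] and was made uniform in time in [5, 3]. S. Wang [6] obtained $e^{-ct}k^2/N^2$ on the torus when $K$ is the divergence of a matrix field of sup norm less than one. For arbitrary strength he obtained $e^{Ck}/N^2$ on a short time interval, and he left open whether the weak-interaction restriction can be lifted. Feng and Z. Wang [7] treated the plane and general circulations, again for large viscosity.

For the Coulomb gas, the best bound I know is $H_N\le C_T$ on $[0,T]$, due to Z. Wang and Zhao [8]; see also [9]. It gives the rate $k/N$. The time-uniform rates on the torus in [10, 11] are $k\log N/N$ for $d=2$ and $kN^{-2/3}$ for $d=3$.

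### New results

**Theorem 1.** Assume (1.1). There are $C,c>0$, depending only on $d,U,M,\rho_0$, with the following properties.

1. For all $N\ge2$ and $1\le k\le N$,
$$\sup_{t\ge0}H_k(t)\le C\,\frac{k^2}{N^2}.$$
In particular, $\sup_t\|F_{k,t}-\rho_t^{\otimes k}\|_{\rm TV}\le Ck/N$.
2. For the vortex model, $H_k(t)\le Ce^{-ct}k^2/N^2$.
3. On $\mathbb R^d$ with $\beta>0$, for every $t>0$ there is $c_t>0$ such that $H_k(t)\ge c_tk^2/N^2$ for all large $N$ and all $2\le k\le N$. The same holds for vortices on $\mathbb R^2$ at all small $t>0$, provided $J\ne0$ and
$$P_0=\iint\frac{(x-y)^{\otimes2}}{|x-y|^2}\,\rho_0(dx)\rho_0(dy)$$
is not a multiple of the identity.

Part 1 also holds on $\mathbb R^2$ without confinement, if $\rho_0$ satisfies (1.1) for some $\kappa>0$. Indeed, $K$ is then homogeneous of degree $-1$. The change of variables $y=x/\sqrt{1+2\kappa t}$, $\tau=(2\kappa)^{-1}\log(1+2\kappa t)$ produces the confined system and preserves relative entropy. We do not treat unequal circulations.

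The passage from global to local estimates rests on a general fact.

**Theorem 2.** Let $\rho$ be a probability measure on a Polish space, and let $F=h\rho^{\otimes N}$ be an exchangeable probability measure with $\int(\log_+h)^2\,dF\le\Lambda$. Then, for $1\le k\le N$,
$$H(F_k\mid\rho^{\otimes k})\le k\,H(F_1\mid\rho)+C(\Lambda)\frac{k^2}{N^2}.$$

The exponent $2$ in the hypothesis cannot be lowered to any $m\in[1,2)$. Let $\rho$ be uniform on $\{\pm1\}$, and mix $\rho^{\otimes N}$ with the uniform law on the two constant sequences, giving the latter weight $N^{-m}$. Then $F_1=\rho$ and the $m$-th moment of $\log_+h$ is bounded. But $H(F_k\mid\rho^{\otimes k})\ge cN^{-m}$ for $k=\lceil4\log_2N\rceil$.

### Method

Monmarché, Ren and Wang [3] control the log-density of a Fokker–Planck flow through its Hamilton–Jacobi–Bellman equation. This yields a time-uniform log-Sobolev inequality (LSI) and decaying Hessian bounds. We obtain both for our flows in Section 3.

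The Hessian decay gives the hypothesis of Theorem 2 for all times (Section 4). It then remains to prove $H_1=O(N^{-2})$. The uniform LSI closes an $L^r$ hierarchy for the particle system killed on a rare set (Section 5). It also gives stability of the linearized flow (Section 6). No step requires a small interaction.

## 2. Proof of Theorem 2

In this section constants depend only on $\Lambda$. We write $\mathsf h^2(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2$ and recall that $\mathsf h^2(P,Q)\le H(P\mid Q)$.

**Proposition 2.1.** Let $(Y_1,\dots,Y_n)$, $n\ge2$, be exchangeable with law $F=h\rho^{\otimes n}$, and suppose $\mathbb E(\log_+h)^2\le\Lambda$. Then $H(F_2\mid F_1^{\otimes2})\le C/n^2$.

*Proof.* Write $F_j=h_j\rho^{\otimes j}$ and $\mu=F_1$. Let $\nu_j$ be the conditional law of $Y_{j+1}$ given $Y_1,\dots,Y_j$. We use two observations.

First, for a function $T\ge0$,
$$\int e^T\,d\rho^{\otimes n}\le C\quad\Longrightarrow\quad\mathbb ET^2\le C'.\tag{2.1}$$
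This follows from $T\le\log_+h+\log_+(e^T/h)$ and $\log_+^2s\le s$.

Second, superadditivity of relative entropy, applied to the conditional law of $(Y_{j+1},\dots,Y_n)$, gives
$$(n-j)H(\nu_j\mid\rho)\le\mathbb E[\log_+h\mid Y_1,\dots,Y_j]+\log_+(1/h_j).\tag{2.2}$$
Since $\mathbb E[1/h_j]\le1$, we get $\mathbb E[H(\nu_j\mid\rho)^2]\le C/n^2$ for $0\le j\le m:=\lfloor n/2\rfloor$. In particular $H(\mu\mid\rho)\le C/n$.

**Step 1: the Hellinger bound.** We start with the conditioning argument used for information-theoretic de Finetti theorems [12]. By the chain rule, the conditional mutual informations satisfy
$$\sum_{j=0}^{m-1}I(Y_{j+1};Y_{j+2}\mid Y_1,\dots,Y_j)=\mathbb EH(\nu_m\mid\rho)-H(\mu\mid\rho)\le C/n.$$
Choose $j<m$ whose term is at most $C/n^2$, and put $\nu=\nu_j$. By convexity,
$$H(F_2\mid\mathbb E[\nu\otimes\nu])\le C/n^2.$$

Write $\nu=f\mu$, so that $\mathbb Ef=1$. Split $f-1=a+b$ with $a=(f-1)\wedge1$ and $b=(f-2)_+$. With norms taken relative to $\mu$,
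$$\|a\|_2^2+\|b\|_1\le C\mathsf h^2(\nu,\mu)\le C\big(H(\nu\mid\rho)+H(\mu\mid\rho)\big).$$
The right side has second moment at most $C/n^2$. Since $\mathbb Eb\le1$, Cauchy–Schwarz gives $|\mathbb E[b(x)a(y)]|^2\le\mathbb E[b(x)a(y)^2]$. Hence
$$\|\mathbb E[a\otimes a]\|_2^2+\|\mathbb E[b\otimes a]\|_2^2+\|\mathbb E[b\otimes b]\|_1\le\mathbb E\big(\|a\|_2^2+\|b\|_1\big)^2\le C/n^2.$$

The density of $\mathbb E[\nu\otimes\nu]$ relative to $\mu^{\otimes2}$ is $1+\mathbb E[(a+b)^{\otimes2}]$. Use $(\sqrt{1+s+s'}-1)^2\le4s^2+2|s'|$ with $s'=\mathbb E[b\otimes b]$, and then the triangle inequality. We obtain
$$\mathsf h^2(F_2,\mu^{\otimes2})\le C/n^2.$$

Let $q=dF_2/d\mu^{\otimes2}$ and $B=\{q>2\}$. The Hellinger bound gives $F_2(B)\le C/n^2$. It also bounds the integral of $q\log q-q+1$ over $B^c$. So it remains to prove
$$\mathbb E[(1_B\log q)(Y_1,Y_2)]\le C/n^2.\tag{2.3}$$

**Step 2: exceptional points.** Define
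$$\omega(x)=\int(q1_B)(x,y)\,\mu(dy),\qquad A=\{h_1<1/2\}\cup\{n\omega>1\}.$$
We have $\int\omega\,d\mu\le C/n^2$ and $\mathsf h^2(\mu,\rho)\le C/n$. Thus $\rho(A)\le C/n$.

Let $V=\#\{i:Y_i\in A\}$. Since $\rho^{\otimes n}(V=v)\le C^v/v!$, (2.1) gives $\mathbb E[V^2(1+\log_+V)]\le C$.

Write $q(x,y)=\frac{h_2(x,y)}{h_1(x)}\cdot\frac1{h_1(y)}$, and apply $s\log s\le(s\log s-s+1)+s$ to the first factor. The part of (2.3) where $Y_1\in A$ is then at most
$$2F_2(B)+\mathbb E[1_A(Y_1)H(\nu_1\mid\rho)]+\mathbb E\Big[1_A(Y_1)1_A(Y_2)\log_+\frac1{h_1(Y_2)}\Big].$$
By (2.2) and exchangeability, the second term is at most
$$\frac1{n-1}\Big(\frac1n\mathbb E[V\log_+h]+\rho(A)\Big)\le\frac C{n^2}.$$
Using $V\log_+s\le V\log_+V+s$, the third term is at most
$$\frac1{n(n-1)}\mathbb E\sum_i1_A(Y_i)\,V\log_+\frac1{h_1(Y_i)}\le\frac{\mathbb E[V^2\log_+V]+n\rho(A)}{n(n-1)}\le\frac C{n^2}.$$
The part where $Y_2\in A$ is symmetric.

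**Step 3: the remaining pairs.** Put
$$\phi=1_{B\cap(A^c\times A^c)}\log q,\qquad\omega'(x)=\int(e^{\phi(x,y)}-1)\,\rho(dy).$$
Since $\rho\le2\mu$ on $A^c$, we have $n\omega'\le2$ and $\int\omega'\,d\rho\le C/n^2$.

For $i\le m$ let $T_i=\sum_{j>m}\phi(Y_i,Y_j)$. Let $T=\max_iT_i$ and $V'=\#\{i\le m:T_i>0\}$. Then
$$\int e^T\,d\rho^{\otimes n}\le1+n\int\big((1+\omega')^n-1\big)\,d\rho\le C.$$
Under $\rho^{\otimes n}$ and given $(Y_j)_{j>m}$, the variable $V'$ is binomial. Its mean is at most $n\sum_{j>m}\omega'(Y_j)$, because $\phi$ is symmetric and $1_{\phi>0}\le e^\phi-1$. Hence
$$\int e^{V'}\,d\rho^{\otimes n}\le\Big(\int e^{2n\omega'}\,d\rho\Big)^n\le C.$$
By (2.1), $m(n-m)\,\mathbb E\phi(Y_1,Y_2)\le\mathbb E[V'T]\le C$. This proves (2.3). ∎

*Proof of Theorem 2.* Let
$$\tau_k=H(F_k\mid F_1^{\otimes k})=H(F_k\mid\rho^{\otimes k})-kH(F_1\mid\rho).$$
The function $s\log_+^2s$ is convex, so marginals of $F$ inherit the hypothesis. For $2k\le N$, apply Proposition 2.1 to $\lfloor N/k\rfloor$ blocks of $k$ variables. This gives
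$$\tau_{2k}=2\tau_k+H(F_{2k}\mid F_k^{\otimes2})\le2\tau_k+Ck^2/N^2.$$
Since $\tau_1=0$, induction gives $\tau_k\le Ck^2/N^2$ for dyadic $k\le N$. As $\tau_k$ is nondecreasing, this covers all $k\le N/2$. For larger $k$ use $\tau_k\le\sqrt\Lambda$. ∎

## 3. The mean-field flow

### Regularization

Let $W=\frac1{N-1}\sum_{i<j}g(x_i-x_j)$, and let $\mathsf L$ be the particle generator. Put $\mathcal V=W+\sum_i|x_i|^2+C_N$, omitting the quadratic term on the torus. A direct computation gives $\mathsf L\mathcal V\le C_N\mathcal V$ away from collisions. So the particles neither collide nor explode.

Let $p_\tau$ be the heat kernel and $g^\varepsilon=p_\varepsilon*g$. As $\varepsilon\to0$, the particle laws for $g^\varepsilon$ converge weakly to $F_t$, since $\nabla g^\varepsilon\to\nabla g$ locally uniformly away from $0$. The mean-field flows also converge. This follows from the uniform bounds below and from uniqueness in $L^1\cap L^\infty$, which is a consequence of Duhamel's formula.

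Relative entropy is jointly lower semicontinuous. It therefore suffices to prove the upper bounds for $g^\varepsilon$, uniformly in small $\varepsilon$.

**From now on $g$ means $g^\varepsilon$**, and constants do not depend on $\varepsilon$, $N$, $k$ or time. We have
$$|\nabla g(x)|\le C(|x|+\sqrt\varepsilon)^{1-d},\qquad\nabla\cdot K\ge-\beta,\tag{3.1}$$
$$\nabla g(x-y)\cdot J\big(\nabla U(x)-\nabla U(y)\big)=0.\tag{3.2}$$
Moreover $|g|\le C(1+|\log|x||)$ if $d=2$, and $|g|\le C/|x|$ if $d=3$. The quadratic form of $g$ is nonnegative on measures of total mass zero.

For finite $p$, $\|\cdot\|_p$ denotes the $L^p$ norm relative to the appropriate tensor power of $\rho_t$. Set
$$V_t=g*\rho_t,\qquad\theta_t=\log\rho_t+U+\beta V_t,\qquad\mathsf j_t=\nabla\theta_t-J\nabla V_t,$$
so that $\partial_t\rho=\nabla\cdot(\rho\,\mathsf j)$.

### Uniform estimates

We use the following case of [3, Theorem 4.5], which builds on Conforti's reflection coupling [13].

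**HJB estimate.** Let $w$ be a classical solution on $\mathbb R^d$, with derivatives of polynomial growth, of
$$\partial_tw=\Delta w-|\nabla w|^2+\tilde b_t\cdot\nabla w+\varphi_t.\tag{3.3}$$
Suppose $\tilde b_t+\nabla U$, $\varphi_t$ and $\nabla w_0$ are bounded in $C_b^3$, uniformly in $t$. Then, with $\varpi(s)=Ce^{-cs}/\sqrt{s\wedge1}$,
$$\|\nabla w_t\|_\infty\le Ce^{-ct}+\int_0^t\varpi(t-s)\|\varphi_s\|_\infty\,ds,$$
$$\|\nabla^2w_t\|_\infty\le\varpi(t)+\int_0^t\varpi(t-s)\big(\|\nabla\varphi_s\|_\infty+\|\nabla w_s\|_\infty\big)\,ds.$$

We also use that a probability density $e^{-U+f}$ with $f$ Lipschitz satisfies an LSI, with a constant depending only on $d$, $U$ and $\|\nabla f\|_\infty$ [14].

**Proposition 3.1.** Uniformly in $t\ge0$:

(a) $\nabla(\log\rho_t+U)$, $\nabla^2\log\rho_t$ and $\nabla b_t$ are bounded. In particular, $C^{-1}e^{-U-C|x|}\le\rho_t\le Ce^{-U+C|x|}$.

(b) $\rho_t$ and all its tensor powers satisfy the LSI $\operatorname{Ent}(v^2)\le C\|\nabla v\|_2^2$, and hence a Poincaré inequality.

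(c) $\|\nabla^2\theta_t\|_\infty\le Ce^{-ct}$.

*Proof.* **Smoothness.** Since $\nabla\cdot b_t\ge-C$, Nash's argument gives $\|\rho_t\|_\infty\le C$ (see [3, Proposition A.1]). Also $\|K*f\|_\infty\le C\|f\|_{L^1\cap L^\infty(dx)}$. So $K*\rho_t$ is bounded, and all moments of $\rho_t$ are bounded.

Let $n_j(t)=\max_{i\le j}\|\nabla^i\rho_t\|_{L^1\cap L^\infty(dx)}$, and suppose $n_{j-1}$ is bounded. Duhamel's formula for the heat or Ornstein–Uhlenbeck semigroup gives, for $0<t-s\le1$,
$$n_j(t)\le C(t-s)^{-1/2}+C\int_s^t(t-\tau)^{-1/2}\big(1+n_j(\tau)\big)\,d\tau.$$
When $s=0$, the first term may be replaced by $C$. The singular Grönwall lemma bounds $n_j$. By induction and interpolation with the moments, $(\rho_t)$ is bounded in the Schwartz space, read as $C^\infty$ on the torus.

**Relaxation.** Let $\mathcal F(\rho)=\int\rho(\log\rho+U+\frac\beta2g*\rho)$. By (3.2) and the antisymmetry of $J$,
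$$\frac d{dt}\mathcal F(\rho_t)=-\|\nabla\theta_t\|_2^2.$$
Along a sequence of times where this dissipation tends to zero, $\rho_t$ converges to a density $\rho_*\propto e^{-U-\beta g*\rho_*}$.

For a density $\rho$, let $\rho^\sharp\propto e^{-U-\beta g*\rho}$ and $\mathcal D=\frac\beta2\iint g(x-y)\,d(\rho-\rho_*)^{\otimes2}\ge0$. As in [15], direct expansion gives
$$\mathcal F(\rho)-\mathcal F(\rho_*)=H(\rho\mid\rho_*)+\mathcal D=H(\rho\mid\rho^\sharp)-H(\rho_*\mid\rho^\sharp)-\mathcal D.$$
Thus $\rho_*$ is the unique minimizer of $\mathcal F$. It is therefore radial on $\mathbb R^d$ and constant on $\mathbb T^d$, and so it is stationary.

The densities $\rho_t^\sharp$ satisfy a uniform LSI, so $H(\rho_t\mid\rho_t^\sharp)\le C\|\nabla\theta_t\|_2^2$. Grönwall's lemma gives $H(\rho_t\mid\rho_*)\le Ce^{-ct}$. By Pinsker's inequality and interpolation, every Schwartz seminorm of $\rho_t-\rho_*$ decays exponentially.

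**The log-density.** Put $E_t=K*(\rho_t-\rho_*)$. Then $w_t=-\log(\rho_t/\rho_*)$ solves (3.3) with
$$\tilde b_t=2\nabla\log\rho_*-b_t,\qquad\varphi_t=\nabla\cdot E_t+E_t\cdot\nabla\log\rho_*.$$
By (3.1), $\sup_x(1+|x|)|\nabla^jE_t(x)|$ decays exponentially for each $j$. So does every $C_b^j$ norm of $\varphi_t$.

Differentiating the Feynman–Kac formula for $e^{-w}$ shows that the spatial derivatives of $w$ are bounded on bounded time intervals, uniformly in $\varepsilon$. On $\mathbb R^d$, the HJB estimate now gives
$$\|\nabla w_t\|_\infty+\|\nabla^2w_t\|_\infty\le Ce^{-ct}.$$
On the torus, the Feynman–Kac formula gives $\rho_t\ge c$, and the same bound follows from the convergence in $C^\infty$.

Finally, $\theta_t=-w_t+\beta g*(\rho_t-\rho_*)+\text{const}$. This proves (a) and (c), and (a) implies (b). ∎

For fixed $N$ and $\varepsilon$, the $N$-particle relative densities that we differentiate below are bounded on bounded time intervals. They solve uniformly parabolic equations with Lipschitz drift and bounded potential. The usual cutoff arguments therefore justify our energy identities.

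## 4. A global likelihood bound

For a symmetric kernel $w$, define
$$\bar w(x,y)=\iint w\,d(\delta_x-\rho_t)\,d(\delta_y-\rho_t),\qquad\mathcal U_t[w]=\frac1{N-1}\sum_{i<j}\bar w(x_i,x_j).$$
We regard $g$ as the kernel $g(x-y)$. As in the modulated free energy method [16], we use the weight
$$Q_t=e^{-\beta\mathcal U_t[g]}\rho_t^{\otimes N}.$$
Put $\mathsf a=M\nabla\theta-J\nabla U$ and $\psi_t(x,y)=\nabla g(x-y)\cdot(\mathsf a(x)-\mathsf a(y))$. By (3.2) and Proposition 3.1(c),
$$|\psi_t(x,y)|\le Ce^{-ct}|x-y|\,|\nabla g(x-y)|,\qquad\|\psi_t\|_2\le Ce^{-ct}.\tag{4.1}$$
The definitions also give
$$\beta\rho\,\mathsf j=J\nabla\rho-\rho\,\mathsf a.\tag{4.2}$$

**Lemma 4.1.** $\mathsf L^*Q_t-\partial_tQ_t=\mathcal U_t[\psi_t]\,Q_t$.

*Proof.* We have $\log Q=-\beta W+\sum_i(\theta-U)(x_i)-\frac{\beta N}2\int V\rho$. Hence
$$\mathsf L^*Q=\sum_i\nabla_i\cdot\big(Q(\nabla\theta(x_i)-J\nabla_iW)\big).$$
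With $\Theta=\Delta\theta+\nabla\theta\cdot(\nabla\theta-\nabla U)$, this reads
$$\frac{\mathsf L^*Q}Q=\sum_i\big(\Theta(x_i)+\nabla_iW\cdot\mathsf a(x_i)\big)=\sum_i\Theta(x_i)+\frac1{N-1}\sum_{i<j}\psi(x_i,x_j).$$

Similarly, $\partial_t\log\rho=\Theta+\nabla V\cdot\mathsf a$. By (4.2),
$$\beta\,\partial_tV(x)=-\int\nabla g(x-y)\cdot\mathsf a(y)\,\rho(dy).$$
Therefore $\partial_t\theta=\Theta+\int\psi(\cdot,y)\rho(dy)$ and $\beta\frac d{dt}\int V\rho=\iint\psi\,d\rho^{\otimes2}$. Subtracting $\partial_t\log Q$ gives the claim. ∎

Bounds of the next kind are proved in [8, 9]. We include a short proof that gives the uniformity we need.

**Lemma 4.2.** There is a function $\delta_t=C_0e^{-ct}$ such that
$$\int e^{-2\beta\mathcal U_t[g]}\,d\rho_t^{\otimes N}\le C,\qquad\int e^{\mathcal U_t[\psi_t]/\delta_t}\,dQ_t\le C.$$

*Proof.* We first show that there is a universal $c_0>0$ such that
$$w\ge-c_0,\quad\sup_x\|w(x,\cdot)\|_2\le c_0\quad\Longrightarrow\quad\int e^{-\mathcal U[w]}\,d\rho^{\otimes N}\le2.\tag{4.3}$$
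The statistic $\mathcal U[w]$ is the average over subsets $S\subset\{1,\dots,N\}$ of $\sum_{i\in S}\Xi(x_i)$, where $\Xi=\frac2{N-1}\sum_{j\notin S}\bar w(\cdot,x_j)$. By Jensen's inequality, it suffices to treat one nonempty $S$.

The function $\Xi$ has mean zero and $\Xi\ge-8c_0\ge-1$. Since $e^{-s}\le1-s+s^2$ for $s\ge-1$, integration over $(x_i)_{i\in S}$ gives at most
$$e^{N\|\Xi\|_2^2}\le e^{16\zeta^2/N},\qquad\zeta=\Big\|\sum_{j\notin S}\bar w(\cdot,x_j)\Big\|_2.$$
The summands are independent, centered, and of norm at most $2c_0$. The bounded differences inequality gives $\mathbb P(\zeta>2c_0\sqrt N(1+s))\le e^{-s^2/2}$. This proves (4.3) for small $c_0$.

Now let $\varepsilon\le\eta\le1$. Up to an additive constant, $g=g^\eta+g_{\rm s}$ with $g_{\rm s}=\int_\varepsilon^\eta p_\tau\,d\tau\ge0$. Since $\|g_{\rm s}\|_{L^2(dx)}\le C\eta^{1/4}$, we can fix $\eta$ so that
$$4\beta\sup_{t,x}\|g_{\rm s}(x-\cdot)\|_2\le c_0/2.$$

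Positivity of the quadratic form of $g^\eta$ gives
$$-\mathcal U[g^\eta]\le\frac1{2(N-1)}\sum_i\overline{g^\eta}(x_i,x_i)\le\frac CN\sum_i(1+|x_i|).$$
So $\int e^{-s\,\mathcal U[g^\eta]}\,d\rho^{\otimes N}\le C_s$ for every $s\ge0$.

Next, $|x||\nabla g(x)|\le C(1+\beta g_{\rm s}(x))$. For $d=2$ this is (3.1). For $d=3$, put $z=|x|+\sqrt\varepsilon$. Either $2z^2>\eta$, in which case $1/z\le C$, or $g_{\rm s}(x)\ge\int_{z^2}^{2z^2}p_\tau(x)\,d\tau\ge c/z$.

By (4.1), we can therefore choose $C_0$ so that $|\psi_t|/\delta_t\le c_0/4+\beta g_{\rm s}$. Then (4.3) applies to both $4\beta g_{\rm s}$ and $2\beta g_{\rm s}-2\psi_t/\delta_t$. Cauchy–Schwarz finishes the proof. ∎

For $L\ge1$, let $F_t^L$ solve $\partial_tF^L=\mathsf L^*F^L$ with initial value $1_{\{\beta\mathcal U_0[g]\le L\}}\rho_0^{\otimes N}$. Then $0\le F_t^L\le F_t$. The truncation is needed because, for $d=3$, the exponential moments of $\mathcal U_0[g]$ blow up as $\varepsilon\to0$.

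**Proposition 4.3.** The measure $F_t-F_t^L$ has mass at most $CL^{-11/4}$. There is $\gamma>0$ such that, for every measurable set $S$,
$$F_t^L(S)\le Ce^{L/2}\rho_t^{\otimes N}(S)^\gamma.\tag{4.4}$$
Consequently, $h_t=F_t/\rho_t^{\otimes N}$ satisfies
$$\sup_{t,N}\int(\log_+h_t)^{5/2}\,dF_t<\infty.\tag{4.5}$$

*Proof.* For $p\ge2$, martingale differences satisfy $\|\sum D_j\|_p^2\le C_p\sum\|D_j\|_p^2$. Applying this in both indices gives $\|\mathcal U_0[g]\|_{11/4}\le C\|\bar g\|_{11/4}\le C$. Markov's inequality gives the mass bound.

For (4.4) we use Gross's device of a varying exponent $p=p(t)>1$. Put
$$z=F^L/Q,\quad Z=\int z^p\,dQ,\quad\nu=z^pQ/Z,\quad\mathcal S=\int\log\frac{d\nu}{dQ}\,d\nu,\quad\alpha=1-\frac1p.$$
By Lemma 4.1,
$$Z'=p'\int z^p\log z\,dQ-4\alpha\int|\nabla z^{p/2}|^2\,dQ+(p-1)\int z^p\,\mathcal U[\psi]\,dQ.$$
The Gibbs variational inequality and Lemma 4.2 give $\int\mathcal U[\psi]\,d\nu\le\delta_t(\mathcal S+C)$. Therefore
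$$\frac d{dt}\log\|z\|_{L^p(Q)}\le(\alpha'+\alpha\delta_t)\mathcal S+C\delta_t-\frac{4\alpha}{pZ}\int|\nabla z^{p/2}|^2\,dQ.\tag{4.6}$$

Choose $\alpha(t)=\frac12\exp(-\int_0^t\delta_s\,ds)$. Since $\delta$ is integrable, $\alpha\ge2\gamma$ for some $\gamma>0$, and
$$\|z_t\|_{L^{p(t)}(Q_t)}\le C\|z_0\|_{L^2(Q_0)}\le Ce^{L/2}.$$
Lemma 4.2 also gives $Q_t(S)\le C\rho_t^{\otimes N}(S)^{1/2}$. Hölder's inequality now proves (4.4).

Finally, for large $s$ take $S=\{h_t>e^s\}$ and $L=\gamma s$. Then $F_t(\log h_t>s)\le Cs^{-11/4}+Ce^{-\gamma s/2}$, which implies (4.5). ∎

## 5. Time-uniform $L^r$ bounds after rare killing

We use an $L^r$ hierarchy in the spirit of Bresch, Jabin and Soler [17]. For kinetic systems on finite time intervals, Jiang and Wu [18] combine such a hierarchy with conditioning of the initial law and clipping of the far field. Here we kill the process when the far field is large, and the uniform LSI removes the dependence on time.

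Fix $r=802$. Let $\mathsf k(x)=C|x|^{1-d}\ge|K(x)|$, and let $a_0$ be a constant with $\mathsf k*\rho_t\le a_0-1$ for all $t$. For $\ell>0$, put $\mathsf k_>=\mathsf k1_{|x|>\ell}$ and $\mathsf k_<=\mathsf k-\mathsf k_>$. Define
$$\mathcal B=\Big\{\max_i\frac1{N-1}\sum_{j\ne i}\mathsf k_>(x_i-x_j)>a_0\Big\}.$$

Fix a target time $T$. If $T\le2N$, set $t_0=t_1=0$. Otherwise set $t_0=T-2N$ and $t_1=T-N$. On $[0,T]$, let $\tilde F$ solve
$$\partial_t\tilde F=\mathsf L^*\tilde F-\lambda N1_{t\ge t_0}1_{\mathcal B}\tilde F,\qquad\tilde F_0=F_0^L,\quad L=N^{4/5}.$$
Then $\tilde F$ is exchangeable and $0\le\tilde F\le F^L$. Let $m_t$ be its mass, and write $\tilde h_k=\tilde F_k/\rho^{\otimes k}$.

**Proposition 5.1.** One can choose $\ell$ and $\lambda$, independently of $N,T,\varepsilon$, so that
$$\tilde F_t(\mathcal B)\le Ce^{-cN},\qquad m_0-m_t\le Ce^{-cN},\qquad1-m_t\le CN^{-2}$$
on $[0,T]$, and $\|\tilde h_2\|_r\le C$ on $[t_1,T]$.

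*Proof.* For any fixed $\ell$, Hoeffding's inequality gives $\rho_t^{\otimes N}(\mathcal B)\le Ce^{-cN}$. The first three bounds follow from Proposition 4.3, since killing lasts for a time at most $2N$.

Let $v=\tilde h_k^{r/2}$ and $Z_k=\|v\|_2^2$. Write $\tilde{\mathbb E}_k$ for conditional expectation under $\tilde F$ given $x_1,\dots,x_k$. For $i\le k$ put
$$\pi=\tilde{\mathbb E}_k1_{\mathcal B},\qquad I_i=\frac1{N-1}\sum_{j\le k,\,j\ne i}K(x_i-x_j),\qquad O_i=\tilde{\mathbb E}_k\frac1{N-1}\sum_{j>k}K(x_i-x_j).$$
For $t\ge t_0$, the marginal equation gives
$$Z_k'=-\frac{4(r-1)}r\|\nabla v\|_2^2+(r-1)\sum_{i\le k}\int\nabla_i(v^2)\cdot\big(I_i+O_i-K*\rho(x_i)\big)-r\lambda N\int\pi v^2,$$
where the integrals are against $\rho^{\otimes k}$.

**Internal forces.** Integrate by parts and symmetrize in $i,j$. By (3.1) and the bound on $\nabla^2\log\rho$,
$$\sum_i\int\nabla_i(v^2)\cdot I_i\le\frac C{N-1}\sum_{i\ne j}\int v^2\big(1+|x_i-x_j|^{2-d}\big)\le C\sum_i\|v\|_2\big(\|v\|_2+\|\nabla_iv\|_2\big).$$
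For $d=3$, the last step is Cauchy–Schwarz and Hardy's inequality for $v\sqrt\rho$ in the variable $x_i$, together with
$$\int|\nabla(v\sqrt\rho)|^2\,dx=\int\Big(|\nabla v|^2-\tfrac12v^2\Delta\log\rho-\tfrac14v^2|\nabla\log\rho|^2\Big)\,d\rho.$$

**External forces.** Let $\epsilon_\ell=C\|\mathsf k_<\|_{L^{r/(r-1)}(dx)}$. This tends to zero with $\ell$, because $r>d$. The definition of $\mathcal B$ and Hölder's inequality give
$$|O_i|\le a_0+\|\mathsf k_>\|_\infty\pi+\epsilon_\ell\,\frac{\|\tilde h_{k+1}(x_1,\dots,x_k,\cdot)\|_r}{\tilde h_k}.$$
Hence
$$\int v^2|O_i|^2\le3a_0^2Z_k+3\|\mathsf k_>\|_\infty^2\int\pi v^2+3\epsilon_\ell^2Z_k^{1-2/r}Z_{k+1}^{2/r}.$$

Apply Young's inequality, and take $\lambda$ to be a large multiple of $\|\mathsf k_>\|_\infty^2$. The killing then absorbs the terms containing $\pi$, and
$$Z_k'\le-\|\nabla v\|_2^2+C_1kZ_k\big(1+\epsilon_\ell^2(Z_{k+1}/Z_k)^{2/r}\big).$$
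The constant $C_1$ does not depend on $\ell$. For $k=N$ the term with $Z_{k+1}$ is absent, and the inequality also holds before $t_0$.

**Closing the hierarchy.** Since $\int\tilde h_k\le1$, Jensen's inequality under the law $\tilde h_k^r\rho^{\otimes k}/Z_k$ gives $\operatorname{Ent}(v^2)\ge Z_k\log Z_k/(r-1)$. By the uniform LSI, $y_k=\log Z_k$ satisfies
$$y_k'\le-c_1y_k+C_1k\big(1+\epsilon_\ell^2e^{2(y_{k+1}-y_k)/r}\big).$$

Set $R_0=2C_1/c_1$, and fix $\ell$ with $\epsilon_\ell^2e^{2R_0/r}\le1$. Let $\bar y=\max_k(y_k-R_0k)$. At a maximizing index $k<N$ we have $y_{k+1}-y_k\le R_0$. Therefore $\bar y'\le-c_1\bar y$ almost everywhere after $t_0$.

If $t_0=0$, then $\bar y(0)\le0$. Otherwise, Jensen's inequality and the inequality for $k=N$ give $y_k(t_0)\le y_N(t_0)\le R_0N$. So $\bar y\le R_0Ne^{-c_1N}$ after $t_1$. In both cases $y_2\le C$ on $[t_1,T]$. ∎

## 6. The first marginal

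For a kernel $\Gamma$, define
$$\|\Gamma\|_*^2=\int\|\Gamma(x,\cdot)\|_{5/3}^2\,\rho(dx).$$
Take $N$ large enough that $m_t\ge1/2$. Let $\hat F=\tilde F/m$, with relative marginal densities $\hat h_k$, and put
$$u=\hat h_1-1,\qquad\Gamma(x,y)=\hat h_2(x,y)-\hat h_1(x)-\hat h_1(y)+1.\tag{6.1}$$

### The pair correlation

**Lemma 6.1.** On $[t_1,T]$, we have $\|\Gamma\|_*\le C/N+CN^{-1/400}\|u\|_2$.

*Proof.* Since $\hat F\le2F$, the bound (4.5) also holds for $\hat F$. Superadditivity and Pinsker's inequality give $\|u\|_1\le CN^{-1/2}$. Hence
$$\|u\|_{5/3}\le\|u\|_1^{1/2}\|u\|_5^{1/2}\le CN^{-1/4}.$$
We have $\Gamma=G+u\otimes u$ with $G=\hat h_2-\hat h_1\otimes\hat h_1$, so it suffices to bound $G$.

Define
$$S(x)=\Big\|\sqrt{\hat h_2(x,\cdot)}-\sqrt{\hat h_1(x)\hat h_1}\Big\|_2^2,\qquad R(x)=\|\hat h_2(x,\cdot)\|_r.$$
Then $S\le2\hat h_1\le2R$. Propositions 2.1 and 5.1 give $\int S\,d\rho\le CN^{-2}$ and $\int R^r\,d\rho\le C$. Factor $G$ as a difference of squares and use $\frac35=\frac12+\frac1{10}$. This gives
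$$\|G(x,\cdot)\|_{5/3}^2\le CS(x)\,\|\hat h_2(x,\cdot)\|_5.\tag{6.2}$$

Let $D(x)$ be the entropy, relative to $\rho$, of the conditional law of $x_2$ given $x_1=x$. By (2.2) and (4.5), $\int D^{5/2}\,d\hat F_1\le CN^{-5/2}$. Pinsker's inequality and interpolation between $L^1$ and $L^9$ give
$$\|\hat h_2(x,\cdot)-\hat h_1(x)\|_5\le CR(x)D(x)^{1/20}.$$
On $\mathcal G=\{D\le N^{-1/10},\ R\le N^{1/400}\}$, the right side is at most $CN^{-1/400}$. We bound $\int\|G(x,\cdot)\|_{5/3}^2\,d\rho$ on three sets.

- On $\mathcal G\cap\{\hat h_1\le2\}$, the integrand is at most $CS$ by (6.2). The contribution is at most $CN^{-2}$.
- On $\mathcal G\cap\{\hat h_1>2\}$, write $G(x,\cdot)=(\hat h_2(x,\cdot)-\hat h_1(x))-\hat h_1(x)u$. Its norm is at most $CN^{-1/400}|u(x)|$. The contribution is at most $CN^{-1/200}\|u\|_2^2$.
- On $\mathcal G^c$, the integrand is at most $C\hat h_1R$ by (6.2). The contribution is at most
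$$CN^{1/400}\hat F_1(D>N^{-1/10})+C\int_{R>N^{1/400}}R^2\,d\rho\le CN^{\frac1{400}-\frac94}+CN^{-\frac{r-2}{400}}\le CN^{-2}.\qquad∎$$

### The singular source

**Lemma 6.2.** For a symmetric kernel $\Gamma$, a smooth vector field $v$ and $0<s\le1$,
$$\iint|v(x)-v(y)|\,|K(x-y)|\,|\Gamma|\,d\rho^{\otimes2}\le C\|\Gamma\|_*\big(s^{-4/5}\|v\|_2+s^{1/5}\|\nabla v\|_2\big).$$

*Proof.* On $\{|x-y|>s\}$, use symmetry, Hölder's inequality and
$$\sup_x\|K(x-\cdot)1_{|x-\cdot|>s}\|_{5/2}\le Cs^{-4/5}.$$

For $|x-y|\le s$, use the standard inequality $|v(x)-v(y)|\le C|x-y|(\mathsf m(x)+\mathsf m(y))$. Here $\mathsf m$ is the maximal function of $|\nabla v|$ over radii at most $2$. With $\bar\rho(x)=\sup_{B(x,1)}\rho$, we have
$$\big\||x-\cdot|^{2-d}1_{|x-\cdot|\le s}\big\|_{5/2}\le Cs^{1/5}\bar\rho(x)^{2/5}.$$
So this region contributes at most $Cs^{1/5}\|\Gamma\|_*(\int\mathsf m^2\bar\rho^{4/5}\,d\rho)^{1/2}$.

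By Proposition 3.1(a), $\bar\rho(x)^{4/5}\rho(x)\le C\inf_{B(x,2)}\rho$. The Hardy–Littlewood inequality for $|\nabla v|\sqrt\rho$ therefore bounds the last integral by $C\|\nabla v\|_2^2$. ∎

### Linear stability

**Lemma 6.3.** Let $f_t=u_t\rho_t$ have integral zero and solve, for $t\ge t_1$,
$$\partial_tf=\Delta f-\nabla\cdot(bf)-\nabla\cdot(\rho\,K*f)-\nabla\cdot\Big(\rho\int K(x-y)\Gamma_t(x,y)\rho(dy)\Big)+\rho\,\mathsf e_t,\tag{6.3}$$
where $\Gamma_t$ is symmetric and $\int\mathsf e_t\,d\rho_t=0$. Then, for some $c_2>0$,
$$\|u_t\|_2\le Ce^{-c_2(t-t_1)}\|u_{t_1}\|_2+C\sup_{t_1\le s\le t}e^{-c_2(t-s)}\big(\|\Gamma_s\|_*+\|\mathsf e_s\|_2\big).$$

*Proof.* Write $f=f^{(1)}+f^{(2)}$, where $f^{(1)}$ starts from zero and solves (6.3) without the term $\nabla\cdot(\rho\,K*f)$. Put $u^{(i)}=f^{(i)}/\rho$. Both parts have mean zero.

**The first part.** Let $\phi_s$ solve $\partial_s\phi+\Delta\phi+b_s\cdot\nabla\phi=0$ backward from a function $\phi_t\in C_b^\infty$ with $\int\phi_t\,d\rho_t=0$ and $\|\phi_t\|_2=1$. The mean of $\phi_s$ under $\rho_s$ stays zero, and
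$$\frac d{ds}\|\phi_s\|_2^2=2\|\nabla\phi_s\|_2^2,\qquad\frac d{ds}\|\nabla\phi_s\|_2^2\ge2\|\nabla^2\phi_s\|_2^2-C\|\nabla\phi_s\|_2^2.$$
The uniform Poincaré inequality gives $\|\phi_s\|_2\le e^{-c(t-s)}$. Put $\tau=(t-s)\wedge1$. Integrating the two relations against $e^{c(t-s)}$ and $\tau e^{c(t-s)}$ respectively gives
$$\int_{t_1}^te^{c(t-s)}\big(\|\nabla\phi_s\|_2^2+\tau\|\nabla^2\phi_s\|_2^2\big)\,ds\le C.$$

By duality and the oddness of $K$,
$$\int\phi_tf_t^{(1)}=\int_{t_1}^t\Big[\frac12\iint\big(\nabla\phi_s(x)-\nabla\phi_s(y)\big)\cdot K(x-y)\,\Gamma_s\,d\rho_s^{\otimes2}+\int\phi_s\mathsf e_s\,d\rho_s\Big]ds.$$
Lemma 6.2 at scale $\sqrt\tau$ bounds the double integral by
$$C\|\Gamma_s\|_*\,\tau^{-2/5}\big(\|\nabla\phi_s\|_2+\sqrt\tau\,\|\nabla^2\phi_s\|_2\big).$$
Since $\tau^{-4/5}$ is locally integrable, Cauchy–Schwarz gives the claimed bound for $u^{(1)}$.

**The second part.** Put $P=g*f^{(2)}$ and $\xi=u^{(2)}+\beta P$. Then
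$$\partial_tf^{(2)}=\nabla\cdot\big(f^{(2)}\mathsf j+\rho\nabla\xi-\rho J\nabla P-\rho\,K*f^{(1)}\big).$$
Let $\mathcal E=\frac12\int\xi f^{(2)}$. The kernel $g$ is nonnegative on mass-zero measures and bounded in $L^2(\rho^{\otimes2})$, so
$$\tfrac12\|u^{(2)}\|_2^2\le\mathcal E\le C\|u^{(2)}\|_2^2.$$
The Poincaré inequality gives $\mathcal E\le C\|u^{(2)}\|_2\|\nabla\xi\|_2$, and hence $\mathcal E\le C\|\nabla\xi\|_2^2$.

We have $\mathcal E'=\int\xi\,\partial_tf^{(2)}-\frac12\int(u^{(2)})^2\partial_t\rho$. Integration by parts gives
$$\mathcal E'=-\|\nabla\xi\|_2^2+\int u^{(2)}\nabla P\cdot(J\nabla\rho-\beta\rho\,\mathsf j)\,dx+\int\nabla\xi\cdot K*f^{(1)}\,d\rho.$$
By (4.2), the middle term equals $\frac12\iint\psi_t\,f^{(2)}\otimes f^{(2)}$. By (4.1) it is at most $Ce^{-ct}\mathcal E$. Schur's test gives $\|K*f^{(1)}\|_2\le a_0\|u^{(1)}\|_2$. Thus
$$\mathcal E'\le(-c+Ce^{-ct})\mathcal E+C\|u^{(1)}\|_2^2.$$
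Grönwall's lemma concludes the proof, after decreasing $c_2$. ∎

## 7. Proof of Theorem 1

### Part 1

By (4.5) and Theorem 2, it suffices to prove $H_1(T)\le C/N^2$ for large $N$.

On $[t_1,T]$, the difference $\hat F_1-\rho$ solves (6.3), with $u$ and $\Gamma$ as in (6.1) and
$$\mathsf e(x)=\lambda N\big(\hat F(\mathcal B)-\hat F(\mathcal B\mid x_1=x)\big)\hat h_1(x).$$
Proposition 5.1 gives $\|\mathsf e\|_1\le Ce^{-cN}$ and $\|\mathsf e\|_r\le CN$. Hence $\|\mathsf e\|_2\le Ce^{-cN}$.

If $t_1=0$, then $\|u_0\|_2^2\le1/m_0-1\le CN^{-2}$. Otherwise $T-t_1=N$ and $\|u_{t_1}\|_2\le C$. In both cases, Lemmas 6.1 and 6.3 show that the finite quantity $\mathcal M=\sup_{t_1\le t\le T}e^{-c_2(T-t)}\|u_t\|_2$ satisfies
$$\mathcal M\le C/N+CN^{-1/400}\mathcal M.$$
For large $N$, this gives
$$\|\hat h_1(T)-1\|_2\le C/N.\tag{7.1}$$

It remains to restore the removed mass $\sigma=1-m_T\le CN^{-2}$. If $\sigma>0$, write $F_T=(1-\sigma)\hat F_T+\sigma\check F$. The law $\check F$ is exchangeable and $\sigma\check F\le F_T$. Superadditivity, Cauchy–Schwarz and (4.5) give
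$$\sigma H(\check F_1\mid\rho_T)\le\frac1N\Big(\sigma\int\log_+h_T\,d\check F+\sigma\log\frac1\sigma\Big)\le\frac{C\sqrt\sigma}N\le\frac C{N^2}.$$
Convexity of relative entropy and (7.1) yield $H_1(T)\le C/N^2$. ∎

### Part 2

Here $\beta=0$, so $Q=\rho^{\otimes N}$ and $F^L=F$. By the uniform LSI, the last term of (4.6) is at most $-c_3\alpha\mathcal S$ for $p\le4$. Once $\delta_t\le c_3/2$, we let $\alpha'=c_3\alpha/2$ until $p=4$, and keep $p=4$ afterwards. Thus $\|h_t\|_4\le C$ for all $t\ge t_*$, where $t_*$ is a constant.

For $t\ge t_*$, Lemma 4.1, the Poincaré inequality and (4.1) give
$$\frac d{dt}\|h-1\|_2^2\le-2\|\nabla h\|_2^2+\|h\|_4^2\,\|\mathcal U[\psi]\|_2\le-c\|h-1\|_2^2+Ce^{-ct}.$$
So $\|h_t-1\|_2\le Ce^{-ct}$.

Now define $u$ and $\Gamma$ by (6.1) with $F$ in place of $\hat F$. The orthogonal Hoeffding decomposition gives numbers $s_j\ge0$, with $s_1=\|u\|_2^2$ and $s_2=\|\Gamma\|_2^2$, such that
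$$\|F_k/\rho^{\otimes k}-1\|_2^2=\sum_{j=1}^k\binom kj s_j\qquad(1\le k\le N).$$
Since $\binom kj\le(k/N)^j\binom Nj$, it follows that
$$\|\Gamma_t\|_*\le Ce^{-ct}/N,\qquad H_k(t)\le k\|u_t\|_2^2+Ce^{-ct}k^2/N^2.$$

Take $T=t_*$ in Section 5. As $m_0=1$, the relative densities of $F_T$ and $\hat F_T$ differ by at most $Ce^{-cN}$ in $L^1$. Both are bounded in $L^4$, so (7.1) gives $\|u_{t_*}\|_2\le C/N$. Lemma 6.3, started at $t_*$ with $\mathsf e=0$, then gives $\|u_t\|_2\le Ce^{-ct}/N$. Part 1 covers $t\le t_*$. ∎

### Part 3

We return to the unregularized system on $\mathbb R^d$. Let $\Sigma_t$ be the covariance of $\rho_t$, and put
$$\Sigma_t^0=e^{-2\kappa t}\Sigma_0+\kappa^{-1}(1-e^{-2\kappa t})I.$$
Since $K$ is odd, $\sum_iX_i$ is an Ornstein–Uhlenbeck process with covariance $N\Sigma_t^0$, and $X_1(t)$ has the same mean as $\rho_t$. On the other hand, with $z=x-y$,
$$\Big(\frac d{dt}+2\kappa\Big)(\Sigma_t-\Sigma_t^0)=\frac12\iint\big(K(z)\otimes z+z\otimes K(z)\big)\,d\rho_t^{\otimes2}.$$
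If $\beta>0$, the right side has positive trace. If $\beta=0$, its value at $t=0$ is $-(JP_0-P_0J)/(4\pi)\ne0$. So at the stated times there is a vector $v$ with $a:=v\cdot(\Sigma_t^0-\Sigma_t)v\ne0$.

Let $\xi_i=v\cdot(x_i-\int x\,d\rho_t)$. Under $\rho_t$ this variable is centered and sub-Gaussian. Since $H_1(t)\to0$, we have $\int\xi_1^2\,dF_t\to v\cdot\Sigma_tv$. Expanding the variance of $\sum_i\xi_i$ gives
$$(N-1)\int\xi_1\xi_2\,dF_t\longrightarrow a.$$

Under $\rho_t^{\otimes k}$, the variable $\Phi=k^{-1}\big[(\sum_{i\le k}\xi_i)^2-\sum_{i\le k}\xi_i^2\big]$ is centered and subexponential, uniformly in $k$. Thus $\log\int e^{s\Phi}\,d\rho_t^{\otimes k}\le Cs^2$ for $|s|\le c$. The Gibbs variational inequality gives
$$H_k(t)\ge s(k-1)\int\xi_1\xi_2\,dF_t-Cs^2.$$
Taking $s=c'\operatorname{sgn}(a)\,k/N$ with $c'>0$ small completes the proof. ∎

## References

1. D. Lacker, *Hierarchies, entropy, and quantitative propagation of chaos for mean field diffusions*, Probab. Math. Phys. 4 (2023).
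2. D. Lacker, L. Le Flem, *Sharp uniform-in-time propagation of chaos*, Probab. Theory Relat. Fields 187 (2023).
3. P. Monmarché, Z. Ren, S. Wang, *Time-uniform log-Sobolev inequalities and applications to propagation of chaos*, 2024.
4. P.-E. Jabin, Z. Wang, *Quantitative estimates of propagation of chaos for stochastic systems with $W^{-1,\infty}$ kernels*, Invent. Math. 214 (2018).
5. A. Guillin, P. Le Bris, P. Monmarché, *Uniform in time propagation of chaos for the 2D vortex model and other singular stochastic systems*, J. Eur. Math. Soc., doi:10.4171/JEMS/1413.
6. S. Wang, *Sharp local propagation of chaos for mean field particles with $W^{-1,\infty}$ kernels*, arXiv:2403.13161.
7. X. Feng, Z. Wang, *Quantitative propagation of chaos for 2D viscous vortex model with general circulations on the whole space*, arXiv:2411.14266.
8. Z. Wang, X. Zhao, *Uniform partition-function estimates for Coulomb modulated energy at all positive temperatures*, arXiv:2609.00867.
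9. M. G. Delgadino, R. S. Gvalani, M. Rosenzweig, *Sharp mean-field estimates for diffusive log/Riesz gases in the Hilbert–Schmidt regime*, arXiv:2609.02743. See also Delgadino and Gvalani, arXiv:2506.22083.
10. A. Chodron de Courcel, M. Rosenzweig, S. Serfaty, *Sharp uniform-in-time mean-field convergence for singular periodic Riesz flows*, Ann. Inst. H. Poincaré C, doi:10.4171/AIHPC/105.
11. J. Lee, P. Ghosal, *Uniform-in-time and uniform-in-temperature particle approximations of Coulomb MMD flows*, arXiv:2610.15950.
12. M. Berta, L. Gavalakis, I. Kontoyiannis, *A third information-theoretic approach to finite de Finetti theorems*, arXiv:2304.05360.
13. G. Conforti, *Coupling by reflection for controlled diffusion processes*, Ann. Appl. Probab. 33 (2023).
14. S. Aida, I. Shigekawa, J. Funct. Anal. 126 (1994), 448–475; R. Holley, D. Stroock, J. Stat. Phys. 46 (1987), 1159–1194.
15. A. Nitanda, D. Wu, T. Suzuki, *Convex analysis of the mean field Langevin dynamics*, AISTATS 2022; L. Chizat, *Mean-field Langevin dynamics: exponential convergence and annealing*, TMLR 2022.
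16. D. Bresch, P.-E. Jabin, Z. Wang, *Mean field limit and quantitative estimates with singular attractive kernels*, Duke Math. J. 172 (2023).
17. D. Bresch, P.-E. Jabin, J. Soler, *A new approach to the mean-field limit of Vlasov–Fokker–Planck equations*, Anal. PDE (2025).
18. N. Jiang, J. Wu, *Quantitative propagation of chaos on arbitrary finite time intervals for the three-dimensional repulsive Vlasov–Poisson–Fokker–Planck equation*, arXiv:2610.40422.
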